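\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{Ass}{Assumption}
\newtheorem{rmq}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Op}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title{A Kellogg theorem for hypoelliptic diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In \cite{Tar}, Tardif gave a cone condition for a point to be regular for Dudley's diffusion. We describe the set of all irregular points, for any diffusion satisfying H\"ormander's condition in dimension at least three. We first prove that a Borel set is semipolar if and only if, outside a polar set, it has $\sigma$-finite Hausdorff measure of codimension two. For the heat, Kolmogorov and Dudley operators we identify the non-polar part with a union of Lipschitz graphs, which characterizes the polar sets of critical dimension. We then determine when semipolar sets are polar (Hunt's hypothesis). For analytic vector fields this happens exactly when no hypersurface is characteristic and the drift lies generically in the span of the diffusion fields and their first brackets.
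\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{Dud}, Dudley constructed the diffusion which plays the role of Brownian motion in special relativity. Its lift to the Poincar\'e group has a generator of the form
\begin{equation}\label{op}
\Op=\frac12\sum_{i=1}^m X_i^2+X_0,
\end{equation}
and satisfies H\"ormander's condition only with the help of the drift $X_0$. Thinness for this process was studied by Tardif \cite{Tar}. That article extends to operators with drift the description of the singularity of the Green function due to Ben Arous and Gradinaru \cite{BAG}. It deduces a Wiener criterion for subsets of homogeneous cones, and a Poincar\'e cone condition. Wiener tests are also known for the heat equation \cite{EG} and for Kolmogorov operators \cite{KLT,Gar}; see \cite{JKL} for equations with Gaussian bounds.

Such tests examine one point at a time. For the Laplacian they are complemented by the theorem of Kellogg and Evans: the irregular boundary points of any open set form a polar set. For a general diffusion one only knows that they form a \emph{semipolar} set, a countable union of sets without regular points. Semipolar sets are the exceptional sets of non-symmetric potential theory. The assertion that they are polar is \emph{Hunt's hypothesis}, which under duality is equivalent to the maximum principle for bounded potentials \cite{BG70}. It fails for the heat equation because of the hyperplanes of constant time, and for Dudley's diffusion because of spacelike hypersurfaces. Two questions arise. What are the semipolar sets of \eqref{op}? For which operators are they polar?

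The first question has been studied for the heat equation in $\R^{d+1}$. Taylor and Watson \cite{TW} compared polarity with parabolic Hausdorff measures, for which $d$ is the critical dimension. Hansen and Netuka \cite{HN} solved an open problem by showing that sets of finite critical measure are semipolar; their theorem holds for general Green functions, with a measure built from their level sets. For $d=1$, Antunovi\'c, Burdzy, Peres and Ruscher \cite{ABPR} studied isolated intersections of the Brownian graph with the graph of a function, and found that the answer is delicate for Cantor functions. On the second question, Hunt's hypothesis holds under the sector condition \cite{Sil}, which covers drifts that are smooth combinations of the $X_i$ and $[X_i,X_j]$. For constant coefficients it holds exactly when the drift is in the range of the diffusion matrix, see \cite{HS}. We know of no geometric characterization of semipolar sets, even for the heat equation, and of no necessary and sufficient condition for Hunt's hypothesis for a general class of degenerate diffusions.

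In this article we address both questions. In Section \ref{sec2} we characterize the semipolar sets of every operator \eqref{op} satisfying H\"ormander's condition by a Hausdorff measure (Theorem \ref{thm1}). No regularity of the bracket structure is assumed. For a class of operators containing the classical examples and Dudley's, we show that these sets are, up to polar sets, the countable unions of Lipschitz graphs in the direction of the drift (Theorem \ref{thm2}). A set of finite critical measure is then polar if and only if it is purely unrectifiable. This is a counterpart, for the positive kernel of $\Op$, of David's theorem on analytic capacity \cite{Dav}. In Section \ref{sec3} we give a necessary and sufficient condition for Hunt's hypothesis when the vector fields are analytic or left invariant (Theorem \ref{thm3}). In particular, Kellogg's theorem can fail even though $X_1,\dots,X_m$ alone generate the tangent space. We end with the heat equation and the Poincar\'e group. The longer proofs are in the appendix.

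\section{Semipolar sets of a general hypoelliptic diffusion}\label{sec2}

Let $X_0,\dots,X_m$ be smooth vector fields on a connected manifold $\M$ of dimension $n\ge3$, whose Lie algebra has rank $n$ at every point. Let $(x_t)$ solve
\[
dx_t=\sum_{i=1}^mX_i(x_t)\circ dB^i_t+X_0(x_t)\,dt .
\]
The indices $i,j$ of vector fields run over $1,\dots,m$. For a Borel set $E$, put $T_E=\inf\{t>0:x_t\in E\}$. A point $x$ is \emph{regular} for $E$ if $\Prob_x(T_E=0)=1$, and $E^r$ is the set of such points. The set $E$ is \emph{thin} if $E^r=\emptyset$, and \emph{polar} if $\Prob_x(T_E<\infty)=0$ for all $x$. A set is \emph{semipolar} if it is contained in a countable union of thin sets.

Let $\rho$ be the control distance in which $X_0$ has order two, recalled below. We write $B(x,r)$ for its balls and $|\cdot|$ for a smooth volume, and we set
\[
F(x,r)=\frac{r^2}{|B(x,r)|},\qquad
\Ha(E)=\lim_{\eps\to0}\,\inf\Big\{\sum_k\frac{|B(y_k,r_k)|}{r_k^2}\ :\ E\subset\bigcup_kB(y_k,r_k),\ r_k<\eps\Big\}.
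\]
If the graded dimension $Q$ is constant, $\Ha$ is locally comparable to the Hausdorff measure of dimension $Q-2$. The \emph{parabolic set} of $\Op$ is
\[
Z=\big\{x\in\M\ :\ X_0(x)\notin \mathrm{Vect}\{X_i(x),\,[X_i,X_j](x)\}\big\}.
\]

\begin{thm}\label{thm1}
A Borel set $E$ is semipolar if and only if it is the union of a polar set and a set of $\sigma$-finite $\Ha$-measure. In that case $E\setminus Z$ is polar.
\end{thm}

We call \emph{drift graph} a compact set $K$ for which there are $c,s_0>0$ such that
\begin{equation}\label{graph}
\rho(e^{sX_0}x,y)\ge c\sqrt s\qquad\text{for all }x,y\in K,\ 0<s\le s_0 .
\end{equation}
Thus $K$ avoids a cone around the drift line issued from each of its points. This is modelled on the intrinsic Lipschitz graphs of \cite{FSS}. Let $G$ be the Green function of a small neighbourhood of $x$. The next assumption says that the drift line lies in a cone where $G$ has its maximal size.

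\begin{Ass}\label{ass}
For every $x\in Z$, $\ \liminf_{s\downarrow0}\,G(x,e^{sX_0}x)/F(x,\sqrt s)>0$.
\end{Ass}

\begin{thm}\label{thm2}
\begin{enumerate}[(i)]
\item A drift graph has finite $\Ha$-measure, and a Borel subset of it is polar if and only if it is $\Ha$-null.
\item Under Assumption \ref{ass}, a Borel set is semipolar if and only if it is covered by a polar set and countably many drift graphs.
\end{enumerate}
\end{thm}

Since $E\setminus E^r$ is always semipolar, both theorems apply to the irregular boundary points of an arbitrary open set. Combining them gives the following.

\begin{cor}\label{corV}
Under Assumption \ref{ass}, a Borel set of $\sigma$-finite $\Ha$-measure is polar if and only if it meets every drift graph in an $\Ha$-null set.
\end{cor}

Here is the idea of the proofs. If a set is thin but not polar, the probability of hitting it is close to $1$ just before a visit and small just after. This jump forces the equilibrium measure to have the largest possible density at all small scales, which gives the bound on $\Ha$. The derivatives of the potential along $X_1,\dots,X_m$ are square integrable, so they vanish when we zoom in at a typical point. The jump must then be produced by $X_0$ alone, which is possible only on $Z$. Conversely, near a drift graph we construct a function which jumps across it and has integrable derivatives elsewhere, and this excludes polarity.

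\subsection{Control distance and a priori estimates}

All the notions above are local. We fix a small coordinate ball $U$, whose exit time $\tau$ has bounded expectation, we kill the diffusion at $\tau$, and we use Lebesgue measure. All points lie in a fixed compact subset of $U$. All radii, and the diameters of the sets under study, are small. We write $A_r=\{\rho(\cdot,A)<r\}$.

For $J=(j_1,\dots,j_k)\in\{0,\dots,m\}^k$, let $X^J$ be the iterated bracket of $X_{j_1},\dots,X_{j_k}$. Its \emph{order} $\|J\|$ is $k$ plus the number of zeros in $J$. Fix $\ell\ge2$ such that the brackets of order at most $\ell$ span near $\bar U$. Then $\rho(x,y)$ is the infimum of the $\delta$ such that $x$ and $y$ are joined in unit time by a path with velocity $\sum_{\|J\|\le\ell}a_J(t)X^J$, where $|a_J|<\delta^{\|J\|}$. Other choices of $U$ and $\ell$ change $\rho$ and $\Ha$ locally by bounded factors. We use three known results.

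\begin{enumerate}[(a)]
\item (\cite[Proposition 1.1 and Theorem 1]{NSW}.) The function $\rho$ is a metric which defines the topology, and for $s<r$,
\begin{equation}\label{vol}
c\,(r/s)^3\le |B(x,r)|/|B(x,s)|\le C\,(r/s)^{n\ell}.
\end{equation}
\item (\cite[Theorem 7]{NSW}, \cite[Theorem 4.1]{Str}.) Let $\BB$ be the unit ball of $\R^n$. There are charts $\Phi=\Phi_{x,r}:\BB\to B(x,r)$ with $\Phi(0)=x$, $\Phi(\frac12\BB)\supset B(x,cr)$, and Jacobian comparable to $|B(x,r)|$. The pull-backs of the fields $r^{\|J\|}X^J$, $\|J\|\le\ell$, are bounded in every $C^k(\BB)$ and span $\R^n$, uniformly in $x$ and $r$. In particular, for $\xi\in\frac12\BB$ and $\xi'\in\BB$,
\begin{equation}\label{chart}
c\,r|\xi-\xi'|\le\rho(\Phi(\xi),\Phi(\xi'))\le C\,r|\xi-\xi'|^{1/\ell}.
\end{equation}
\item (\cite{Bony}, \cite[Theorem 5 and its corollary]{NSW}; see \cite[Section 2]{Tar}.) The occupation measure of the killed diffusion has a density $G(x,\cdot)$, and $G$ is smooth off the diagonal. We put $G(x,x)=0$. For $\chi\in C_c^\infty(U)$,
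\begin{equation}\label{fund}
\chi(x)=-\int G(x,y)\Op\chi(y)\,dy,\qquad \chi(y)=-\int G(x,y)\Op^*\chi(x)\,dx .
\end{equation}
With $r=\rho(x,y)$ and derivatives in either variable,
\begin{equation}\label{green}
G(x,y)\le CF(x,r),\qquad |X^JG(x,y)|\le C_J\,r^{-\|J\|}F(x,r).
\end{equation}
\end{enumerate}

\begin{lem}\label{tools}
\begin{enumerate}[(i)]
\item For any $A$ and $r$ there is a smooth $\chi:U\to[0,1]$, equal to $1$ on $A$ and supported in $A_r$, with $r|X_i\chi|+r^2|X_iX_j\chi|+r^2|X_0\chi|\le C$.
\item If $\eps\le1$, $|s|\le r^2$ and $\rho(x,y)\le\eps r$, then $\rho(e^{sX_0}x,e^{sX_0}y)\le C\eps^{1/\ell}r$.
\item If $f$ is smooth and $\rho(x,y)\le r$, then
\[
|f(y)-f(x)|\le C\Big(r\sum|X_if(x)|+r^2\sum|X_jX_if(x)|+r^2|X_0f(x)|+r^3\|f\|_{C^3}\Big).
\]
\item If $r=\rho(x,y)\ge2\rho(x,x')$, then
\[
|G(x,y)-G(x',y)|+|G(y,x)-G(y,x')|\le C\,\frac{\rho(x,x')}{r}\,F(x,r).
\]
\item $c\,r^2\le\int_{B(y,r)}G(z,y)\,dz\le Cr^2$ and $\int_{B(y,r)}G(y,z)\,dz\le Cr^2$.
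\item $\Ha(A)\le C\liminf_{r\to0}r^{-2}|A_r|$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), transport a fixed bump function by $\Phi_{x,r/2}$, for $x$ in a maximal $c'r$-separated subset of $A$, with $c'$ small. The resulting functions $\chi_x$ have supports of bounded overlap by \eqref{vol}, and we take $\chi=1-\prod(1-\chi_x)$. For (ii), the flow is Lipschitz in the chart $\Phi_{x,Cr}$, and we apply \eqref{chart}. For (iii), integrate $\sum a_JX^Jf$ along a path from $x$ to $y$. On this path $X^Jf=X^Jf(x)+O(r)$, and a second integration gives $|X_if|\le|X_if(x)|+r\sum_j|X_jX_if(x)|+O(r^2)$. Integrating \eqref{green} along a path gives (iv). The upper bounds in (v) follow from \eqref{green} by summing over dyadic annuli. The lower bound follows from \eqref{fund}, applied to the function in (i) with $A=\{y\}$. For (vi), use a maximal $r$-separated subset of $A$ and \eqref{vol}.
\end{proof}

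A \emph{clock} at $x$ is a polynomial $T_x$ of degree at most two such that $T_x$, $X_iT_x$ and $X_jX_iT_x$ vanish at $x$, and $X_0T_x(x)=1$.

\begin{lem}\label{clock}
Every $x\in Z$ has a clock. If $x$ and $y$ have clocks with coefficients bounded by $N$, and $\rho(x,y),\rho(y,z)\le r$, then
\begin{equation}\label{cocycle}
|T_y(z)|\le C_N\,\rho(y,z)^2,\qquad |T_x(z)-T_x(y)-T_y(z)|\le C_N\,r^3 .
\end{equation}
In particular, for $x\in Z$ we have $\rho(x,e^{sX_0}x)\ge c_x\sqrt s$ for small $s>0$.
\end{lem}

\begin{proof}
Choose a covector $\lambda$ which vanishes on the $X_i(x)$ and $[X_i,X_j](x)$, with $\lambda(X_0(x))=1$. The numbers $\lambda(DX_i(x)X_j(x))$ are symmetric in $(i,j)$ and depend linearly on the vector $X_j(x)$. They therefore equal $H(X_i(x),X_j(x))$ for some symmetric bilinear form $H$. Take $T_x(z)=\lambda(z-x)-\frac12H(z-x,z-x)$.

The first inequality is Lemma \ref{tools}(iii). Put $f=T_x-T_y$. The same lemma, applied to $X_iT_x$, gives $X_if(y)=O(r^2)$, while $X_jX_if(y)$ and $X_0f(y)$ are $O(r)$. Applying it to $f$ gives the second inequality. The last claim follows from $T_x(e^{sX_0}x)=s+O(s^2)$.
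\end{proof}

\subsection{Equilibrium measures of thin sets}

Let $\Prob$ be the law of the diffusion with $x_0$ uniform on $U$. Its occupation measure has a density $h$, which is smooth because $\Op^*h$ is constant, and positive by Lemma \ref{tools}(v). Put $\phi_E(x)=\Prob_x(T_E<\infty)$.

Since the occupation measures are absolutely continuous, the following facts hold for Borel sets $E$ \cite[I.10, II.3, V.1]{BG68}. The function $\phi_E$ and the set $E^r$ are Borel. The set $E$ is polar if $\Prob(T_E<\infty)=0$, or if all its compact subsets are polar. The set $E\setminus E^r$ is semipolar. Finally, the visits to a semipolar set are exhausted by a sequence of stopping times.

The last fact gives an \emph{exhaustion principle}. Let $E$ be semipolar and Borel, and suppose that each non-polar Borel subset of $E$ contains a non-polar compact set of some class. Then $E$ is the union of a polar set and countably many sets of that class. Indeed, a convergent positive combination of the laws under $\Prob$ of the visited points is a finite measure, whose null subsets of $E$ are the polar ones. It suffices to take a countable union of maximal measure.

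\begin{lem}\label{easy}
A Borel set $E$ is polar if $\Ha(E)=0$, and semipolar if $\Ha(E)<\infty$. Points are polar.
\end{lem}

The second statement is the version for $\Ha$ of the theorem of Hansen and Netuka \cite{HN}.

\begin{proof}
Take $\chi$ as in Lemma \ref{tools}(i) with $A=B(y,r)$. By \eqref{fund} the potential $G|\Op\chi|$ dominates $\chi$, so
\[
\Prob(T_{B(y,r)}<\infty)\le\int h\,|\Op\chi|\le C\,|B(y,r)|/r^2 .
\]
Hence $\Ha$-null sets are polar, and points are $\Ha$-null by \eqref{vol}. If $\Ha(E)<\infty$, count the balls of a fine cover which are hit. Fatou's lemma shows that $\Prob$-a.s.\ the path contains finitely many points of $E$. But a path which hits a compact subset of $E\cap E^r$ at some point $y$ returns to $E$ immediately and never returns to $y$, so it contains infinitely many points of $E$. Thus $E\cap E^r$ is polar, and $E$ is semipolar.
\end{proof}

For a compact set $K$, let $\gamma$ be the time of the last visit to $K$, with $\gamma=0$ if $T_K=\infty$. Define the \emph{equilibrium measure} by $h(y)\mu_K(dy)=\Prob(x_\gamma\in dy,\ \gamma>0)$. Then
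\begin{equation}\label{last}
\Prob_x(x_\gamma\in dy,\ \gamma>0)=G(x,y)\mu_K(dy),\qquad \phi_K=G\mu_K,\qquad \Op\phi_K=-\mu_K .
\end{equation}
We recall Chung's argument \cite{Chu}. Put $g_\eps(z)=\eps^{-1}\Prob_z(0<\gamma\le\eps)$. For $f\in C_c(U)$ the Markov property gives
\[
G(fg_\eps)(x)=\E_x\Big[\frac1\eps\int_{(\gamma-\eps)^+}^{\gamma}f(x_t)\,dt\Big]\longrightarrow\E_x[f(x_\gamma);\gamma>0].
\]
Integrating in $x$ shows that $g_\eps\,dz\to\mu_K$ vaguely. Taking $f$ equal to zero near $x$ then proves the first formula away from $x$, and neither side charges $\{x\}$. The other two formulas follow from it and \eqref{fund}.

We say that $K$ is \emph{sparse} if it is compact, not polar, and $\phi_K\le\frac12$ on $K$. A non-polar compact subset of a sparse set is sparse.

\begin{lem}\label{sparse}
Every non-polar semipolar Borel set contains a sparse set. A sparse set $K$ is visited finitely many times and has $|K|=0$. A Borel subset of $K$ is polar if and only if it is $\mu_K$-null.
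\end{lem}

\begin{proof}
The given set contains a thin non-polar compact set $K_0$. Under $\Prob_y$, with $y\in K_0$, we have $T_{K_0}>0$ and the path never returns to $y$. So the points of $K_0$ visited at positive times stay away from $y$. Hence $K_0$ is the union of the sets $\{y\in K_0\cap D:\phi_{K_0\cap D}(y)\le\frac12\}$, where $D$ runs over the closed Euclidean balls with rational centre and radius. One of these sets contains a non-polar compact set, which is sparse.

A sparse set is thin, and each visit to it is the last one with conditional probability at least $\frac12$. So there are finitely many visits, and $\int_Kh=0$. For compact $A\subset K$ we also get $\frac12\Prob(T_A<\infty)\le\int_Ah\,d\mu_K\le\Prob(T_A<\infty)$.
\end{proof}

The next two propositions are proved in the appendix.

\begin{prop}\label{density}
Let $K$ be sparse and put $\theta(y,r)=F(y,r)\,\mu_K(B(y,r))$. Then $\theta\le C$, and $\liminf_{r\to0}\theta(y,r)\ge c>0$ for $\mu_K$-almost every $y$.
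\end{prop}

\begin{prop}\label{blow}
A sparse set $K$ cannot be disjoint from $Z$. Nor can there be a smooth function $f$ and an index $i\ge1$ such that $f=0$ and $X_if\neq0$ at every point of $K$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm1}]
Sufficiency is Lemma \ref{easy}. Let $E$ be semipolar. By Lemma \ref{sparse}, a non-polar Borel subset of $E$ contains a sparse set $K$. By Proposition \ref{density}, there is a compact $K'\subset K$ with $\mu_K(K')>0$, on which $\theta(y,r)\ge c/2$ for all $r\le r_0$. This set is not polar. If $(y_k)$ is a maximal $2r$-separated subset of $K'$, then
\[
\sum_k\frac{|B(y_k,2r)|}{r^2}\le C\sum_k\mu_K(B(y_k,r))\le C\mu_K(K).
\]
So $\Ha(K')<\infty$, and the exhaustion principle gives the decomposition. If $E\setminus Z$ were not polar, it would contain a sparse set, against Proposition \ref{blow}.
\end{proof}

\subsection{Drift graphs}

The field $X_0$ does not vanish on a drift graph $K$, as one sees by taking $x=y$ in \eqref{graph}. After cutting $K$ into finitely many pieces, we may assume that it lies in a small flow box $O$ with coordinates $(\zeta,s)\in\R^{n-1}\times\R$, in which $X_0=\partial_s$. Let $\pi(\zeta,s)=\zeta$, and call \emph{lines} the fibres of $\pi$ in $O$. With $d=\rho(\cdot,K)$, we have
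\begin{equation}\label{cross}
\sqrt{|s|}\le C\big(d(z)+d(e^{sX_0}z)\big)\qquad\text{if }z,\ e^{sX_0}z\in O .
\end{equation}
Indeed, let $s>0$, and suppose that $x,y\in K$ are within $\eps\sqrt s$ of $z$ and $e^{sX_0}z$ respectively. Lemma \ref{tools}(ii) gives $\rho(e^{sX_0}x,y)\le C\eps^{1/\ell}\sqrt s$, so $\eps$ is bounded below by \eqref{graph}.

By \eqref{cross}, each line meets $K_r$ in a set of length at most $Cr^2$. For compact $A\subset K$, Lemma \ref{tools}(vi) then gives
\begin{equation}\label{mink}
|A_r|\le Cr^2|\pi(A_r)|,\qquad \Ha(A)\le C|\pi(A)|,
\end{equation}
where projections are measured in $\R^{n-1}$. The following proposition is proved in the appendix.

\begin{prop}\label{denjoy}
A drift graph $K\subset O$ with $|\pi(K)|>0$ is not polar.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm2}]
(i) The measure is finite by \eqref{mink}, and null sets are polar by Lemma \ref{easy}. A Borel subset of positive measure contains a compact set $A$ with $\Ha(A)>0$. Then $|\pi(A)|>0$, and Proposition \ref{denjoy} applies to $A$.

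(ii) Sufficiency follows from (i) and Theorem \ref{thm1}. For necessity, by Theorem \ref{thm1}, Lemma \ref{sparse} and exhaustion, it is enough to find a non-polar drift graph inside any sparse set $K\subset Z$. Put $\mu=\mu_K$ and $z_r(x)=e^{r^2X_0}x$. The integral
\[
I(x,r)=\int_{B(x,r)}G(x,w)\,\mu(dw)
\]
tends to $0$ with $r$, since $G\mu\le1$. We use Egorov's theorem, Proposition \ref{density}, Assumption \ref{ass} and Lemma \ref{clock}. They give a compact $K'\subset K$ with $\mu(K')>0$, on which $I(\cdot,r)\to0$ uniformly, and $\eta>0$ such that for $x\in K'$ and $r\le\eta$,
\[
\theta(x,r)\ge\eta,\qquad G(x,z_r(x))\ge\eta F(x,r),\qquad \eta r\le\rho(x,z_r(x))\le r .
\]
By Lemma \ref{tools}(iv) there is $\eps\in(0,1)$, independent of $x$ and $r$, such that $G(x,\cdot)\ge\frac\eta2F(x,r)$ on $B(z_r(x),2\eps r)$. If some $y\in K'$ belonged to $B(z_r(x),\eps r)$, we would have
\[
I(x,3r)\ge\frac\eta2F(x,r)\,\mu(B(y,\eps r))\ge\frac{\eta^2}2\,\frac{F(x,r)}{F(y,\eps r)}\ge c(\eta)>0 .
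\]
This is impossible for small $r$. So $K'$ satisfies \eqref{graph}.
\end{proof}

Assumption \ref{ass} holds for heat operators on Carnot groups, by homogeneity. It holds for homogeneous Kolmogorov operators of any step, whose kernel is a Gaussian centred on the drift line. In the appendix we also prove an algebraic condition, which covers kinetic Fokker--Planck operators with smooth coefficients.

\begin{prop}\label{three}
Assumption \ref{ass} holds if the brackets of order at most three span the tangent space at every point of $Z$.
\end{prop}

\section{Hunt's hypothesis, and irregular points in the Poincar\'e group}\label{sec3}

\subsection{When are semipolar sets polar?}

By Lemma \ref{sparse}, Hunt's hypothesis fails exactly when there is a sparse set $K$. All points of $K$ are then irregular boundary points of $U\setminus K$. So the hypothesis is equivalent to Kellogg's theorem for all open sets.

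Hypersurfaces are embedded but need not be closed. The \emph{characteristic set} of a hypersurface is the set of its points where $X_1,\dots,X_m$ are all tangent to it.

\begin{thm}\label{thm3}
\begin{enumerate}[(i)]
\item Hunt's hypothesis fails if $Z$ has positive volume, or if the characteristic set of some smooth hypersurface has positive area.
\item It holds if $Z$ is covered by countably many smooth hypersurfaces whose characteristic sets have zero area.
\item If $\M$ and the vector fields are real analytic, it holds if and only if $Z$ has empty interior and no analytic hypersurface is everywhere tangent to $X_1,\dots,X_m$.
\end{enumerate}
\end{thm}

For left invariant fields, $Z$ is empty or the whole group. This gives:

\begin{cor}\label{lie}
A left invariant H\"ormander diffusion on a Lie group of dimension at least three satisfies Hunt's hypothesis if and only if $X_0\in\mathrm{Vect}\{X_i,[X_i,X_j]\}$.
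\end{cor}

\begin{rmq}
On $\R^4$ take $X_1=\partial_1$, $X_2=\partial_2+x_1\partial_3+\frac12x_1^2\partial_4$ and $X_0=\partial_4$. The fields $X_1,X_2$ alone generate the tangent space, so no hypersurface is everywhere tangent to them. Nevertheless $Z=\R^4$, and Kellogg's theorem fails. The space $\mathrm{Vect}\{X_i,[X_i,X_j]\}$ already appears in the work of Ben Arous and L\'eandre \cite{BAL} on the decay of the heat kernel on the diagonal.
\end{rmq}

In such examples the clocks $T_x$ do not come from a smooth time function. We show that they fit together on a Cantor set of positive volume. The construction adapts to the distance $\rho$ the Lusin type theorems for gradients of Alberti \cite{Alb} and Balogh \cite{Bal}.

\begin{prop}\label{lusin}
If $|Z|>0$, there are a compact set $A\subset Z$ with $|A|>0$, clocks $(T_x)_{x\in A}$ with bounded coefficients, and a continuous function $t:A\to\R$, such that
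\begin{equation}\label{time}
|t(y)-t(x)-T_x(y)|\le C\rho(x,y)^{5/2}\qquad\text{for all }x,y\in A .
\end{equation}
\end{prop}

\begin{proof}
The points having a clock with coefficients bounded by $N$ form a closed set. For some $N$ this set contains a compact $A_0\subset Z$ of positive volume. Put $r_k=2^{-k}$ and $g_k=r_k^{6/5}$, and choose a maximal $r_k$-separated subset $S_k$ of $A_0$.

Fix $x\in A_0$. By \eqref{vol}, the radii $R\in[r_k,2r_k]$ such that $|\rho(x,z)-R|<g_k$ for some $z\in S_k$ form a set of length at most $Cg_k$. By Fubini's theorem there is $R_k\in[r_k,2r_k]$ such that
\[
D_k=\{x\in A_0:\ |\rho(x,z)-R_k|<g_k\text{ for some }z\in S_k\}
\]
has volume at most $Cr_k^{1/5}|A_0|$. For large $k_0$, the compact set $A=A_0\setminus\bigcup_{k\ge k_0}D_k$ has positive volume.

Call \emph{cells of generation $k$} the atoms of the partition of $A$ generated by the balls $B(z,R_l)$, with $z\in S_l$ and $k_0\le l\le k$. They have diameter at most $4r_k$ and mutual distance at least $g_k$. Replace $A$ by a cell of generation $k_0$ of positive volume, and choose a point $x_P$ in each cell $P$. Define $t_{k_0}=T_{x_A}$, and
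\[
t_k=t_{k-1}(x_P)+T_{x_P}\qquad\text{on each cell $P$ of generation }k>k_0 .
\]
By \eqref{cocycle}, $|t_k-t_{k-1}|\le Cr_k^3$. So $t_k$ converges to a continuous function $t$, and $|t-t_k|\le Cr_k^3$.

Let $x\ne y$, and let $P$, of generation $k$, be the last cell containing both points. Then $\rho(x,y)\ge g_{k+1}$, and by \eqref{cocycle},
\[
t(y)-t(x)=T_{x_P}(y)-T_{x_P}(x)+O(r_k^3)=T_x(y)+O(r_k^3).
\]
Since $r_k^3\le Cg_{k+1}^{5/2}$, this proves \eqref{time}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
(i) By Theorem \ref{thm2}(i) and Proposition \ref{denjoy}, it suffices to find a drift graph with a projection of positive measure.

Suppose first that $|Z|>0$. Take $A$ and $t$ as in Proposition \ref{lusin}, with $A$ in a small flow box. Let $x,y\in A$ with $t(x)=t(y)$, and put $z=e^{sX_0}x$. If $\rho(y,z)\le\sqrt s$, then $\rho(x,y)\le2\sqrt s$, and \eqref{cocycle} and \eqref{time} give
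\[
s+O(s^2)=T_x(z)\le C\rho(y,z)^2+O(s^{5/4}).
\]
So every level set of $t$ is a drift graph. If $x$ and $e^{sX_0}x$ are both in $A$, then \eqref{time} gives $|t(e^{sX_0}x)-t(x)|\ge|s|/2$. Hence, on each line, the image of $A$ under $t$ has at least half the length of $A$. By Fubini's theorem, the compact set $\{(\pi(x),t(x)):x\in A\}$ has positive volume, and some level set of $t$ has a projection of positive measure.

Suppose next that $S=\{f=0\}$, with $df\ne0$, has a characteristic set $\Sigma$ of positive area. The set $\Sigma_0=\Sigma\cap\{X_0f=0\}$ has zero area, by the following argument of Derridj \cite{Der}. If a smooth function vanishes almost everywhere on $\Sigma_0$, so do its derivatives tangent to $S$, and in particular those along $X_0,\dots,X_m$. So all the $X^Jf$ vanish almost everywhere on $\Sigma_0$, whereas at each point one of them is non-zero.

Take a small compact set $K\subset\Sigma\setminus\Sigma_0$ of positive area. Lemma \ref{tools}(iii) gives
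\begin{equation}\label{char}
|f(z)|\le C\rho(y,z)^2\qquad\text{for }y\in\Sigma ,
\end{equation}
while $|f(e^{sX_0}x)|\ge cs$ for $x\in K$. So $K$ is a drift graph. We have $|\pi(K)|>0$ because $X_0$ is transversal to $S$ on $K$.

(ii) Let $S=\{f=0\}$ be a piece of one of the hypersurfaces, and let $A$ be a compact subset of its characteristic set $\Sigma$. By \eqref{char}, $A_r$ lies in $\{|f|\le Cr^2\}$, and it lies within Euclidean distance $Cr$ of $A$. Since $A$ has zero area, $|A_r|=o(r^2)$. So $\Sigma$ is $\Ha$-null, hence polar. A semipolar subset of $S\setminus\Sigma$ is polar by Lemma \ref{sparse} and Proposition \ref{blow}. We conclude by the last statement of Theorem \ref{thm1}.

(iii) Necessity follows from (i). Conversely, consider the maximal rank on $\M$ of the family $(X_i,[X_i,X_j])$. Since $Z$ has empty interior, adding $X_0$ does not increase it. So $Z$ lies in the set where this rank is not attained, and locally in the zero set of a non-zero analytic function $g$. That zero set is covered by the analytic hypersurfaces $\{\partial^\alpha g=0,\ d\partial^\alpha g\neq0\}$. On a connected analytic hypersurface, the characteristic set is everything or has zero area. Thus (ii) applies.
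\end{proof}

\subsection{The heat equation}

Let $\Op=\frac12\Delta+\partial_t$ on $\R^d\times\R$. Here $\rho$ is comparable to $|x-x'|+|t-t'|^{1/2}$, and $\Ha$ is comparable to the parabolic Hausdorff measure of dimension $d$. The restriction $n\ge3$ was used only for \eqref{vol} and \eqref{green}, which also hold when $d=1$. Taking $s=t'-t$ in \eqref{graph}, we see that drift graphs are, locally, exactly the sets
\begin{equation}\label{hor}
\{(x,f(x)):x\in A\},\qquad A\subset\R^d\text{ compact},\qquad |f(x)-f(x')|\le C|x-x'|^2 .
\end{equation}
These are horizontal Lipschitz graphs in the sense of Mattila \cite{Mat}. The function $f$ need not be locally constant, since $A$ may be a Cantor set of positive measure.

\begin{cor}
For the heat equation, a Borel set is semipolar if and only if it is covered by a polar set and countably many graphs \eqref{hor}. A Borel set of $\sigma$-finite parabolic $d$-measure is polar if and only if it meets each of these graphs in a null set.
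\end{cor}

\subsection{Relativistic diffusion}

We use the framework of \cite[Section 3]{Tar}. The state space is $SO_0(1,d)\ltimes\R^{1,d}$. The fields $X_1,\dots,X_d$ are the left invariant boosts, and $e^{sX_0}(g,\xi)=(g,\xi+s\,ge_0)$. The brackets $[X_i,X_j]$ are the rotations and the $[X_i,X_0]$ are the spatial translations. So $Z$ is the whole group, and $\Ha$ has dimension $Q-2=d(d+3)$. Assumption \ref{ass} holds by Proposition \ref{three}. In this case it is also contained in the estimate of the Green function on homogeneous cones given in \cite{Tar}.

For two nearby points $x=(g,\xi)$ and $y=(g',\xi')$, write $g^{-1}(\xi'-\xi)=(\eta^0,\vec\eta\,)$. Let $|g^{-1}g'|$ be the sub-Riemannian distance from $g$ to $g'$ defined by the boosts. Then $\rho(x,y)$ is comparable to
\[
|g^{-1}g'|+|\eta^0|^{1/2}+|\vec\eta\,|^{1/3}.
\]
Indeed, a path with parameter $\delta$ produces $|g^{-1}g'|=O(\delta)$, $\eta^0=O(\delta^2)$ and $\vec\eta=O(\delta^3)$. Conversely, one goes from $x$ to $y$ by a translation followed by a Lorentz transformation.

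Replacing $x$ by $e^{sX_0}x$ only changes $\eta^0$ into $\eta^0-s$. By \eqref{graph} and \eqref{cross}, a small compact set is therefore a drift graph if and only if its pairs of points satisfy
\begin{equation}\label{simult}
|\eta^0|\le C\big(|g^{-1}g'|^2+|\vec\eta\,|^{2/3}\big).
\end{equation}
This says that, in the rest frame of any point of the set, the other points are almost simultaneous with it.

\begin{cor}[Kellogg theorem in the Poincar\'e group]
For any Borel set $E$, the points of $E$ which are irregular for Dudley's diffusion are covered by a polar set and countably many small compact sets satisfying \eqref{simult}. Each such compact set is semipolar, and it is polar if and only if its Hausdorff measure of dimension $d(d+3)$ is zero.
\end{cor}

\begin{rmq}
\begin{itemize}
\item On the frame bundle of a Lorentzian manifold, the brackets of order at most three of the diffusion of Franchi and Le Jan \cite{FLJ} span the tangent space. So Theorem \ref{thm2} and Corollary \ref{corV} hold in every space-time.
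\item Assumption \ref{ass} can fail, for instance at $v=0$ for $\frac12\partial_v^2+v^2\partial_z+\partial_t$. We do not know whether Theorem \ref{thm2}(ii) remains true without it. Theorems \ref{thm1}, \ref{thm2}(i) and \ref{thm3} do not use it.
\item For fields which are only smooth, Theorem \ref{thm3} does not treat a null set $Z$ which cannot be covered by countably many hypersurfaces. Under Assumption \ref{ass}, Theorem \ref{thm2} settles this case too: Hunt's hypothesis holds if and only if every drift graph is $\Ha$-null.
\end{itemize}
\end{rmq}

\section{Appendix}

\subsection{Proof of Proposition \ref{density}}

Write $\phi=\phi_K$ and $\mu=\mu_K$. Let $\chi$ be the function of Lemma \ref{tools}(i) for $A=B(y,r)$. Then
\[
\mu(B(y,r))\le\int\chi\,d\mu=-\int\phi\,\Op^*\chi\le C|B(y,r)|/r^2,
\]
so $\theta\le C$. For the lower bound we estimate from both sides the quantity
\[
D(y,r)=\frac1{r^2}\int_{B(y,r)}(1-\phi(z))\,G(z,y)\,dz .
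\]

\medskip\noindent\emph{Step 1: $D(y,r)\to0$ as $r\to0$, for $\mu$-almost every $y$.}
We first claim that, $\Prob$-a.s.\ on $\{\gamma>0\}$,
\begin{equation}\label{left}
\lim_{t\uparrow\gamma}\phi(x_t)=1\qquad\text{and}\qquad x_t\ne x_\gamma\ \text{ for }t<\gamma .
\end{equation}
For rational $q>0$, let $S_q$ be the time of the first visit to $K$ after $q$. The martingale $\Prob(S_q<\infty\mid\mathcal F_t)$ is continuous, because the filtration is Brownian. It equals $\phi(x_t)$ for $q<t<S_q$, and it equals $1$ at $S_q$ if $S_q<\infty$. There are finitely many visits, so $\gamma=S_q$ for some $q<\gamma$. This proves the first assertion. The second follows from the strong Markov property at the successive visits, since points are polar.

Let $\Prob^y$ be the conditional law of the path given $\gamma>0$ and $x_\gamma=y$. By the Markov property and \eqref{last}, for $\mu$-almost every $y$ and all Borel $f\ge0$,
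\begin{align*}
\E^y\int_0^\gamma f(x_t)\,dt&=\frac1{h(y)}\int h(z)f(z)G(z,y)\,dz,\\
\E^y\Big(\int_0^\gamma f(x_t)\,dt\Big)^2&=\frac2{h(y)}\iint h(z)f(z)G(z,z')f(z')G(z',y)\,dz\,dz' .
\end{align*}
By Lemma \ref{tools}(v), the variables $V_r=r^{-2}\int_0^\gamma\ind_{B(y,r)}(x_t)\,dt$ are bounded in $L^2(\Prob^y)$. By \eqref{left}, for $\mu$-almost every $y$, the variables
\[
W_r=\sup\{1-\phi(x_t):\ t<\gamma,\ x_t\in B(y,r)\}\in[0,1]
\]
tend to zero $\Prob^y$-a.s. Hence $D(y,r)\le C\,\E^y[V_rW_r]\to0$.

\medskip\noindent\emph{Step 2: there are $R,c,C$ such that $D(y,r)\ge c-C\theta(y,Rr)$ for all $y\in K$.}
Let $R\ge2$, and let $\mu'$ be the restriction of $\mu$ to $B(y,Rr)$. For $z\in B(y,r)$, Lemma \ref{tools}(iv) and the bound $\theta\le C$ give
\[
\int_{B(y,Rr)^c}|G(z,w)-G(y,w)|\,\mu(dw)\le\sum_{k\ge0}\frac{C}{2^kR}\le\frac14,
\]
once $R$ is fixed large enough. Since $\phi(y)\le\frac12$, it follows that
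\[
1-\phi(z)\ge\tfrac14-G\mu'(z)\qquad\text{on }B(y,r).
\]
By Lemma \ref{tools}(v), we can fix $\eps>0$ such that the annulus $\Gamma=B(y,r)\setminus B(y,\eps r)$ satisfies $\int_\Gamma G(z,y)\,dz\ge cr^2$. On $\Gamma$ we have $G(z,y)\le CF(y,r)$. Moreover $\int_\Gamma G(z,w)\,dz\le Cr^2$ for $w\in B(y,Rr)$. Integrating over $\Gamma$ we obtain
\[
D(y,r)\ge c/4-CF(y,r)\,\mu(B(y,Rr)).
\]
By \eqref{vol} this is the claim. The two steps together prove the proposition. \qed

\subsection{Proof of Proposition \ref{blow}}

Let $K$ be sparse, $\phi=\phi_K$ and $\mu=\mu_K$.

\medskip\noindent\emph{Step 1: the energy is negligible at small scales.}
Let $f_k\ge0$ be mollifications of $\mu$. The functions $Gf_k$ are smooth, satisfy $\Op Gf_k\le0$, and converge to $\phi$ off $K$. Let $\Theta\le2$ be smooth, concave and non-decreasing, with $\Theta(s)=s$ on $[0,1]$. Then $w_k=2-\Theta(Gf_k)$ satisfies $0\le w_k\le2$ and $\Op w_k\ge0$, so
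\[
\sum_i(X_iw_k)^2\le\Op(w_k^2).
\]
Integrating against a cut-off function shows that the $X_iw_k$ are bounded in $L^2_{\rm loc}$. Since $|K|=0$, $w_k\to2-\phi$ almost everywhere. So the distributions $X_i\phi$ belong to $L^2_{\rm loc}$.

Put $e=\sum(X_i\phi)^2$. We claim that
\begin{equation}\label{FZ}
F(y,r)\int_{B(y,r)}e\longrightarrow0\qquad\text{for $\mu$-almost every }y .
\end{equation}
This is an argument of Federer and Ziemer \cite{FZ}. By Vitali's covering lemma, the set of $y\in K$ where the upper limit exceeds $\eps$ has $\Ha$-measure at most $C\eps^{-1}\int_Ve$, for every open $V\supset K$. As $|K|=0$, this set is $\Ha$-null, hence polar, hence $\mu$-null.

\medskip\noindent\emph{Step 2: blow-up.}
Fix $y\in K$ satisfying \eqref{FZ} and the conclusion of Proposition \ref{density}. Let $r_k\to0$ and $\Phi_k=\Phi_{y,r_k}$. Let $Y^k_i$ and $Y_0^k$ be the pull-backs of $r_kX_i$ and $r_k^2X_0$. The function $u_k=\phi\circ\Phi_k$ satisfies, on $\BB$,
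\[
\tfrac12\sum_i(Y_i^k)^2u_k+Y_0^ku_k=-\nu_k,\qquad \nu_k=\frac{r_k^2}{|\mathrm{Jac}\,\Phi_k|}\,(\Phi_k^{-1})_*\mu .
\]
By Proposition \ref{density}, the masses $\nu_k(\BB)$ are bounded and $\nu_k(\frac12\BB)$ is bounded below. By \eqref{FZ}, $Y_i^ku_k\to0$ in $L^2(\BB)$.

Along a subsequence, the fields converge smoothly to $Y_0,\dots,Y_m$, the $u_k$ converge weakly to a bounded function $u$, and the $\nu_k$ converge vaguely to a measure $\nu$. In the sense of distributions,
\begin{equation}\label{limit}
Y_1u=\dots=Y_mu=0,\qquad Y_0u=-\nu,\qquad \nu\neq0 .
\end{equation}
Every point of $\supp\nu$ is a limit of points of $\Phi_k^{-1}(K)$.

Below, $\psi\in C_c^\infty(\BB)$ is arbitrary, and $\beta\in C_c^\infty(\R)$ equals $1$ near $0$.

\medskip\noindent\emph{Step 3: the case $K\cap Z=\emptyset$.}
On $K$ we can write $X_0=\sum a_iX_i+\sum a_{ij}[X_i,X_j]$ with Borel coefficients. By Lusin's theorem we may first replace $K$ by a sparse subset on which they are continuous, and then apply Step 2. After rescaling, the terms $a_iX_i$ acquire a factor $r_k$. So the smooth field
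\[
Y=Y_0-\sum a_{ij}(y)[Y_i,Y_j]
\]
vanishes on $\supp\nu$. By \eqref{limit}, $Yu=-\nu$. With $\beta_\eps=\beta(|Y|^2/\eps^2)$ we get
\[
\int\psi\,d\nu=\int\psi\beta_\eps\,d\nu=\int u\,\beta_\eps\dv(\psi Y)+\int u\,\psi\,Y\beta_\eps .
\]
Since $|Y(|Y|^2)|\le C|Y|^2$, the functions $Y\beta_\eps$ are uniformly bounded, and they vanish outside $\{0<|Y|\le C\eps\}$. So the last integral tends to $0$ with $\eps$. The preceding one tends to the integral of $u\dv(\psi Y)$ over $\{Y=0\}$. This is zero, because the derivatives of $\psi Y$ vanish almost everywhere on that set. Hence $\nu=0$, a contradiction.

\medskip\noindent\emph{Step 4: the case $f=0$ and $X_if\ne0$ on $K$.}
The functions $r_k^{-1}f\circ\Phi_k$ vanish at $0$. Their iterated derivatives along the pulled-back brackets are bounded, so they are bounded in every $C^l(\BB)$. A subsequence converges to a smooth function $\hat f$, with
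\[
\hat f=0\text{ on }\supp\nu,\qquad Y_i\hat f=X_if(y)\neq0,\qquad Y_0\hat f=0 .
\]
The zero set of $\hat f$ is a hypersurface, so it is Lebesgue null. Therefore
\[
\int\psi\,d\nu=\int\psi\,\beta(\hat f/\eps)\,d\nu=\int u\,\beta(\hat f/\eps)\dv(\psi Y_0)\longrightarrow0
\]
as $\eps\to0$. Again $\nu=0$, a contradiction. \qed

\subsection{Proof of Proposition \ref{denjoy}}

We use the Lebesgue measure of the flow box, so that $X_0^*=-\partial_s$. We work so close to $K$ that all the balls and arcs below stay in $O$. Each line meets $K$ at most once. Let $P^-$ and $P^+$ be the sets of points of $O$ lying strictly before, and strictly after, a point of $K$ on the same line. We construct a smoothed indicator function of a sawtooth region around $P^-$.

\medskip\noindent\emph{Step 1: separation of past and future.}
Let $p=e^{-sX_0}x\in P^-$ and $q=e^{s'X_0}x'\in P^+$, with $x,x'\in K$. Then $d(p)\le\sqrt s$. If $\rho(p,q)\le8\eps\sqrt s$, Lemma \ref{tools}(ii) gives $\rho(x,e^{(s+s')X_0}x')\le C\eps^{1/\ell}\sqrt s$. For small $\eps$ this contradicts \eqref{graph}. We fix such an $\eps<\frac18$, so that $\rho(p,P^+)\ge8\eps\,d(p)$ on $P^-$.

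For $z\notin K$ put
\[
\sigma(z)=\rho(z,P^-\cup K)/d(z),\qquad W=\{\eps\le\sigma\le2\eps\}.
\]
If $\sigma(z)\le2\eps$, there is $p\in P^-$ with $\rho(z,p)\le3\eps\,d(z)$, and $d(p)\ge d(z)/2$. It follows that $\rho(z,P^+)\ge\eps\,d(z)$. Thus $\sigma>2\eps$ on $P^+$, and
\begin{equation}\label{sep}
\rho(z,P^-\cup K\cup P^+)\ge\eps\,d(z)\qquad\text{for }z\in W .
\end{equation}

\medskip\noindent\emph{Step 2: the packing estimate}
\begin{equation}\label{pack}
\int_W d^{-2}<\infty .
\end{equation}
Let $z\in W$, and let $z'=e^{sX_0}z$ be on the same line. Suppose that $d(z')\le\eta\,d(z)$ with $\eta\le1$. By \eqref{cross}, $|s|\le Cd(z)^2$. If $y\in K$ is closest to $z'$, Lemma \ref{tools}(ii) gives
\[
\rho(z,e^{-sX_0}y)\le C\eta^{1/\ell}d(z).
\]
The point $e^{-sX_0}y$ belongs to $P^-\cup K\cup P^+$, so \eqref{sep} bounds $\eta$ from below. Hence $d\ge c\,d(z)$ on the whole line. In particular, the values of $d$ at the points of $W$ on this line are all comparable to $d(z)$. By \eqref{cross} these points lie in an interval of length $Cd(z)^2$. So the integral of $\ind_Wd^{-2}$ on each line is bounded by a constant, and \eqref{pack} follows.

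\medskip\noindent\emph{Step 3: a function which jumps across $K$.}
Put $r(z)=\eps\,d(z)/4$. Choose a maximal family of points $z_k\in\{\sigma\le\eps\}$ such that the balls $B(z_k,r(z_k)/4)$ are disjoint. Since $d$ is $1$-Lipschitz, the balls $B(z_k,r(z_k))$ cover $\{\sigma\le\eps\}$. The doubled balls lie in $\{\sigma\le2\eps\}$, are locally finite off $K$, and have bounded overlap by \eqref{vol}.

Let $\chi_k$ be given by Lemma \ref{tools}(i), equal to $1$ on the $k$-th ball and supported in its double. Let $\psi$ be a smooth cut-off function, equal to $1$ near $K$ and with small support. Define
\[
v=\psi\cdot\Big(1-\prod_k(1-\chi_k)\Big).
\]
This function is smooth off $K$ and takes values in $[0,1]$. It equals $\psi$ on $\{\sigma\le\eps\}\supset P^-$, and it vanishes on $\{\sigma>2\eps\}\supset P^+$. Off $K$ we have
\[
|X_i^*v|\le C(1+\ind_Wd^{-1}),\qquad |X_i^*X_i^*v|+|X_0^*v|\le C(1+\ind_Wd^{-2}).
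\]
By \eqref{pack}, the pointwise derivatives $X_i^*X_i^*v$ and $X_0^*v$ are integrable on $O\setminus K$. We compute their integrals.

On a line which misses $K$, the integral of $\partial_sv$ is $0$. On a line which meets $K$, the function $v$ rises from $0$ to $1$ before the intersection and vanishes after it, so the integral is $1$. Hence $\int_{O\setminus K}X_0^*v=-|\pi(K)|$.

Next, let $\chi_r$ be given by Lemma \ref{tools}(i) for $A=K_r$. By \eqref{mink} and \eqref{pack},
\[
\Big|\int(1-\chi_r)X_i^*X_i^*v\Big|=\Big|\int X_i\chi_r\,X_i^*v\Big|\le\frac{C|K_{2r}|}{r}+C\int_{W\cap K_{2r}}d^{-2}\longrightarrow0 .
\]
Therefore
\begin{equation}\label{flux}
\int_{O\setminus K}\Op^*v=-|\pi(K)| .
\end{equation}

\medskip\noindent\emph{Step 4: conclusion.}
Suppose that $K$ is polar. Let $\phi_r$ and $\mu_r$ be the hitting probability and the equilibrium measure of the closure of $K_r$. By continuity of the paths, $\phi_r\to0$ off $K$ as $r\to0$. Since $|K|=0$, also $\int h\,d\mu_r=|U|^{-1}\int_U\phi_r\to0$.

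We have $\phi_r=1$ on $K_r$ and $\Op(1-\phi_r)=\mu_r$. Testing this equation against the smooth function $(1-\chi_{r/4})v$, which equals $v$ outside $K_{r/2}$, gives
\[
\int_{O\setminus K}(1-\phi_r)\,\Op^*v=\int(1-\chi_{r/4})\,v\,d\mu_r\longrightarrow0 .
\]
By dominated convergence and \eqref{flux}, the left side tends to $-|\pi(K)|$. So $|\pi(K)|=0$. \qed

\subsection{Proof of Proposition \ref{three}}

Let $x\in Z$, and take $\ell=3$ near $x$. Suppose that $G(x,e^{s_kX_0}x)/F(x,\sqrt{s_k})\to0$ for some sequence $s_k\downarrow0$. Fix $a>0$ so small that, in all the charts, the trajectory of the rescaled drift issued from $0$ stays in $\frac14\BB$ up to time $a$. Put $r_k=\sqrt{s_k/a}$ and $\Phi_k=\Phi_{x,r_k}$.

Along a subsequence, the rescaled fields converge smoothly to $Y_0,\dots,Y_m$. Their brackets of order at most three span $\R^n$. Those of higher order vanish, since each $X^J$ is a smooth combination of brackets of order at most three. By Lemma \ref{clock} and \eqref{chart}, the points $\xi_s=e^{sY_0}0$ are different from $0$ for $0<s\le a$.

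Let $g_k=r_k^{-2}\,G(x,\Phi_k(\cdot))\,|\mathrm{Jac}\,\Phi_k|$. By \eqref{chart}, \eqref{green} and Lemma \ref{tools}(v), these functions are uniformly integrable on $\BB$. A weak limit $g\ge0$ is integrable, and by \eqref{fund} it satisfies
\begin{equation}\label{delta}
\Big(\tfrac12\sum_iY_i^2+Y_0\Big)^*g=-\delta_0 .
\end{equation}
By H\"ormander's theorem, $g$ is smooth off $0$. The $g_k$ are comparable to the functions $G(x,\Phi_k(\cdot))/F(x,r_k)$, which are locally equicontinuous off $0$ by Lemma \ref{tools}(iv). Our supposition therefore implies $g(\xi_a)=0$.

Let $N$ be the zero set of $g$ in $\BB\setminus\{0\}$. By Bony's maximum principle \cite[Th\'eor\`emes 3.1 and 3.2]{Bony}, a trajectory which starts in $N$ stays in $N$, as long as it remains in $\BB\setminus\{0\}$, if it follows either $-Y_0$ or any field of the Lie algebra generated by $Y_1,\dots,Y_m$. Since brackets of order four vanish, conjugating $Y_0$ by a flow of $\sum b_iY_i$ gives the field $Y_0+\sum b_i[Y_i,Y_0]$. Hence, for small parameters $(b_0,b_i,c_J)$, the point
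\[
\Big(\prod_Je^{c_JY^J}\Big)\exp\Big(-\big(\tfrac a2+b_0\big)\big(Y_0+\sum_ib_i[Y_i,Y_0]\big)\Big)\,\xi_a
\]
belongs to $N$. Here $J$ runs over the multi-indices without zeros of order at most three.

The fields $Y_0$ and $[Y_i,Y_0]$ commute. So the partial derivatives of this map at the origin are non-zero multiples of $Y_0$, $[Y_i,Y_0]$ and $Y^J$, evaluated at $\xi_{a/2}$. They span $\R^n$, and $N$ contains a neighbourhood of $\xi_{a/2}$. Following $-Y_0$ for time $a/2$, we find that $g$ vanishes in a neighbourhood of $0$, except possibly on the trajectory through $0$. This contradicts \eqref{delta}. \qed

\end{document}
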